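# Communication and Collusion in First-Price Auctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper shows that bidders with independent private values cannot collude in a first-price or Dutch auction by means of communication and pre-auction side payments. The result holds for any number of symmetric bidders with any bounded value distribution, and for asymmetric bidders with bounded atomless distributions and a binding reserve price. We apply it to auctions with bid increments and to bidders who learn.

## 1. Introduction

This paper determines what bidders can achieve in a first-price auction when they can talk and exchange money, but cannot control each other's bids. Communication may take any number of stages and may involve a mediator. In the Dutch format, it may continue while the clock runs.

Consider a seller who knows her auction rules and the distribution of values, but not how the bidders are organized. In a second-price auction she has reason to worry, since a ring's agreement is self-enforcing (Graham and Marshall, 1987). In a first-price auction, a ring gains if it can enforce bids (McAfee and McMillan, 1992). Without enforcement, a member may outbid the designated winner (Robinson, 1985), so the ring cannot suppress all competition (Marshall and Marx, 2007). Can it suppress some, by keeping its members uncertain about who is meant to win and at what price?

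Lopomo, Marx and Sun (2011) prove that it cannot when there are two symmetric bidders with two possible values. They report numerical evidence for some richer environments. To our knowledge, the general question has remained open.

We answer it with two equivalence theorems. With symmetric bidders, every equilibrium of every communication protocol is efficient and has the competitive price distribution (Theorem 1). With asymmetric bidders, atomless values and a binding reserve price, the winner and the price are almost surely the competitive ones (Theorem 2). In both cases, a bidder's expected side payment is independent of his value. We impose neither budget balance nor participation constraints on the ring.

In allowing a mediator to act during the auction, we follow Makris and Renou (2021). To cover all the information players might receive during a multi-stage game, they emulate it with one mediator who acts at every history. To rule out behavior, they extend an argument of de Oliveira and Lamba (2019) and exhibit a *deviation plan* that pays however the mediator reacts to it. Their mediator knows everything. Ours may observe every action and message, but must learn values from the bidders.

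Our deviation is similarly robust. In a Dutch auction, a bidder who waits longer than recommended can be detected and punished. A bidder who stops the clock early ends the game. We let a bidder imitate a lower type and stop at his competitive bid if the object is still available. With suitable weights, the gains from such deviations add up to a positive number unless the outcome is competitive.

The closest paper is Lopomo, Marx and Sun (2011), which also argues by duality. Feldman, Lucier and Nisan (2016) study correlated equilibria under complete information. Ahunbay and Bichler (2025) obtain uniqueness results for Bayesian coarse correlated equilibria of symmetric auctions, under restrictions on the prior or on bidding strategies. Their concept involves neither reports nor side payments. Pavlov (2023) studies communication in all-pay auctions, where it can help the bidders. It can also help in first-price auctions if the mediator observes values (Āzacis and Vida, 2015; Bergemann, Brooks and Morris, 2017).

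Three ingredients of our proofs have precedents. Raising all low bids to a common level is the uniform upward deviation of Bergemann, Brooks and Morris (2017). Reporting a type redrawn below one's own appears in Bergemann, Brooks and Morris (2020). Adding deviation gains across players follows Nau and McCardle (1990). Our contribution is the combination of the two deviations and the weights placed on them.

## 2. An Introductory Example

This section presents the main computation informally.

**Example 1.** Two bidders have independent values, uniform on $[0,1]$. The competitive bid of type $s$ is $s/2$. A mediator collects reports and privately recommends bids.

For each threshold $s$, consider two deviations. In the first, type $s$ reports a value drawn uniformly from $[0,s]$ and raises any recommendation below $s/2$ to $s/2$. In the second, every type above $s$ reports truthfully and raises recommendations in the same way. Multiply the gain from the first by $s$, add the ex-ante gain from the second, and integrate against $ds/s^2$. In equilibrium, the total is at most zero.

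We compute this total one realization at a time. Let the winner's report be $y$, the loser's report $z$, and the price $p\in(0,1/2]$. The loser's terms are
$$\int_{2p}^1\Big(\max(z,s)-\frac s2\Big)\frac{ds}{s^2}.$$
The winner's terms are the profit of the types who imitate him, less the cost of raising the bid, less the profit he gives up when he imitates others:
$$\int_y^1(s-p)\frac{ds}{s^2}-\int_{2p}^1\Big(\frac s2-p\Big)\frac{ds}{s^2}-\frac{y-p}{y}.$$
The sum is
$$\ln\frac1y-\frac12+\int_{2p}^1(z-s)^+\frac{ds}{s^2}.$$

The price has disappeared, except from a nonnegative term. The expectation of $\ln(1/y)$ is $1/2$ if the higher value always wins, and is larger otherwise. So the allocation must be efficient, and revenue equivalence then leaves the ring nothing to gain. Appendix A justifies the use of weights that are unbounded near zero. ∎

## 3. Auctions and Protocols

### 3.1. The base game

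There are $n\ge2$ risk-neutral bidders, one object and a reserve price $r$. Bidder $i$ privately observes a type $q_i$. Types are independent and uniform on $[0,1]$. His value is $V_i(q_i)$, where $V_i$ is bounded, nondecreasing and right-continuous. Every bounded value distribution, with or without atoms, has such a representation.

We measure bids and prices net of $r$, and put $v_i=(V_i-r)^+$. A bidder may abstain. We write $W$ for the winner and $p\ge0$ for the net price, with $W=0$ and $p=0$ if there is no sale. If bidder $i$ makes the side payment $t_i$, his payoff is
$$(V_i(q_i)-r-p)\mathbf 1\{W=i\}-t_i.$$
For $x\ge0$, let
$$L_i(x)=\{W=0\}\cup\{W\ne i,\ p<x\}.$$
On this event, bidder $i$ does not win but would have won with the bid $x$.

### 3.2. Protocols

A plan describes everything a bidder does: his messages, his payments and his bidding. A random variable $\omega$, independent of the types, collects all randomization by bidders, mediators and the auctioneer.

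**Definition 1.** A *protocol* consists of measurable sets of plans $A_i$ and a measurable map from $(a_1,\dots,a_n,\omega)$ to $(W,p,t_1,\dots,t_n)$, with bounded side payments. Every plan $a_i$ must admit the following modifications. Each leaves $t_i$ unchanged and has the stated effect for all $(a_{-i},\omega)$, where $W$, $p$ and $L_i(x)$ refer to the unmodified plan.

- *A floor at any $x\ge0$.* Bidder $i$ buys at $\max(p,x)$ if $W=i$, and at $x$ on $L_i(x)$. In all other cases he buys at $x$ or not at all.
- *A cap at any $x\in\mathbb R$.* Bidder $i$ never buys above $x$, and still buys at $p$ if $W=i$ and $p\le x$.

An *equilibrium* is a profile of measurable maps $\sigma_i:[0,1]\to A_i$ such that almost every type's plan is a best response.

**Example 2.** Bidders exchange messages over several stages, make payments, and then submit sealed bids. A floor replaces the final bid by the larger of that bid and $x$, and replaces abstention by $x$. A cap withdraws any bid above $x$. This covers rings that include only some bidders. It also covers all correlated equilibria of the strategic form and all communication equilibria (Forges, 1986; Myerson, 1986). ∎

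**Example 3.** Payments are made, and then a clock descends. Bidders and a mediator who observes all actions continue to exchange messages. A floor follows the plan, but stops the clock at $x$ if the object is unsold. A cap withdraws whenever the plan calls for stopping above $x$. ∎

The definition excludes side payments that depend on bids or on who wins. Such payments could serve as fines and thereby enforce bids.

## 4. Equivalence Theorems

### 4.1. Obedient outcomes

We first remove all reference to protocols. Given an equilibrium, let
$$\pi_i(q)=\mathbb E[t_i\mid q_i=q]-\inf_{q'}\mathbb E[t_i\mid q_i=q']\ \ge0 .$$
An *outcome* is a joint law of $(q_1,\dots,q_n,W,p)$, with independent uniform types, together with nonnegative functions $\pi_i$. Put
$$U_i(s)=\mathbb E[(v_i(s)-p)\mathbf 1\{W=i\}\mid q_i=s]-\pi_i(s).$$

**Definition 2.** An outcome is *obedient* if two conditions hold for every $i$.

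(O1) Almost surely $p\le V_i(q_i)-r$ on $\{W=i\}$, and $U_i\ge0$ almost everywhere.

(O2) For almost every pair $(s,q)$, and also for almost every $s$ with $q=s$, we have for all $x\in[0,v_i(s)]$
$$U_i(s)\ge\mathbb E\big[(v_i(s)-x)\mathbf 1_{L_i(x)}+(v_i(s)-\max(p,x))\mathbf 1\{W=i\}\ \big|\ q_i=q\big]-\pi_i(q).\tag{1}$$

**Lemma 1.** *Every equilibrium of every protocol induces an obedient outcome.*

*Proof.* Let type $s$ best respond. He never pays more than his value, since otherwise a cap at $V_i(s)-r$ would be profitable. So $U_i(s)$ is his payoff, up to the constant in the definition of $\pi_i$. Using $\sigma_i(q)$ with a negative cap gives $U_i(s)\ge-\pi_i(q)$ for every $q$. Hence $U_i(s)\ge0$.

If $V_i(s)\ge r$, he can use $\sigma_i(q)$ with the floor $x$. By independence, he then faces the same distribution of $(a_{-i},\omega)$ as type $q$, and earns at least the right side of (1). If $V_i(s)<r$, then $x=0$ and the right side is at most zero. ∎

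Fix an obedient outcome, and define
$$\Delta_i(s)=sU_i(s)-\mathbb E[(v_i(s)-p)\mathbf 1\{W=i,\ q_i<s\}]+\int_0^s\pi_i(q)\,dq.$$
Integrate (1) over the imitated types $q<s$. Separately, integrate its diagonal version over the types above $s$. For almost every $s$ and all $x\in[0,v_i(s)]$, we obtain
$$\mathbb E\Big[\mathbf 1\{q_i<s\}\big((v_i(s)-x)\mathbf 1_{L_i(x)}-(x-p)^+\mathbf 1\{W=i\}\big)\Big]\le\Delta_i(s),\tag{2}$$
$$\mathbb E\Big[\mathbf 1\{q_i>s\}\big((v_i(q_i)-x)\mathbf 1_{L_i(x)}-(x-p)^+\mathbf 1\{W=i\}\big)\Big]\le0.\tag{3}$$
These are the two deviations of Example 1.

### 4.2. A first equivalence theorem: symmetric bidders

Suppose that $V_i=V$ for all $i$, and write $v=v_i$ and $\bar q=\max_iq_i$. The competitive net bid of type $s$ is
$$\beta(s)=s^{1-n}\int_0^sv(q)\,d(q^{n-1}),\qquad\beta(0)=v(0).$$
When values have atoms, this formula describes the usual mixed equilibrium, with the type serving as the randomizing device.

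**Theorem 1.** *With symmetric bidders, every obedient outcome, and hence every equilibrium outcome of every protocol, has the following properties.*

1. *Almost surely, the object is sold if the highest value exceeds $r$, and any winner has the highest value.*
2. *The price $p$ has the same distribution as $\beta(\bar q)$.*
3. *For every $i$, $\pi_i=0$ almost everywhere.*
4. *If the value distribution has no atom above $r$, then $p=\beta(\bar q)$ almost surely.*

Thus the seller's revenue and the bidders' total expected profit from the auction are competitive. No regularity of the distribution is needed, and the reserve price need not bind. With two bidders and two values, we recover the conclusion of Lopomo, Marx and Sun (2011); Section 5.1 treats their setting with bid increments.

The proof, in Appendix A, adds (2) and (3) at $x=\beta(s)$ and integrates against $ds/s^2$.

### 4.3. A second equivalence theorem: asymmetric bidders

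With asymmetric bidders, the competitive equilibrium is typically inefficient and has no closed form. One might expect a ring to gain at least by correcting the allocation. It cannot.

**Theorem 2.** *Suppose that every $V_i$ is strictly increasing and that $\rho_i:=\Pr(V_i(q_i)<r)>0$. Fix an equilibrium of the sealed-bid auction without communication and with uniform tie-breaking. In every obedient outcome, and hence in every equilibrium outcome of every protocol, the winner and the price almost surely coincide with those of this equilibrium. Moreover, every $\pi_i$ is zero almost everywhere.*

The supports may differ and may have gaps, and the probabilities $\rho_i$ may be arbitrarily small. For the existence of an equilibrium without communication, see Jackson and Swinkels (2005). The theorem contains the uniqueness of its outcome, a question studied by Maskin and Riley (2003) and Lebrun (2006).

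The proof, in Appendix B, uses the weight $ds/(s^2u_i(s))$, where $u_i(s)$ is the competitive payoff of type $s$. In other words, it adds up relative gains.

Some assumption on low values is necessary. Let $r=0$, let bidder 1's value lie in $[2,3]$, and let bidder 2's lie in $[0,1]$. For every $b\in[1,3/2]$, there is an equilibrium in which bidder 1 bids $b$ and bidder 2 randomizes uniformly on $[b-1/2,b]$.

## 5. Applications

### 5.1. Bid increments

Actual auctions have bid increments, and actual bidders optimize only approximately. An *$\varepsilon$-protocol* is defined as in Definition 1, except that floors need only be available on a set that meets $[x,x+\varepsilon]$ for every $x\in[0,\max_iv_i(1)]$. An *$\varepsilon$-equilibrium* is a strategy profile in which type $s$ of bidder $i$ can gain at most $e_i(s)$ by deviating, where $\int_0^1e_i\le\varepsilon$.

**Proposition 1.** *Assume the hypotheses of Theorem 1 or of Theorem 2. Consider $\varepsilon_k$-equilibria of $\varepsilon_k$-protocols, with $\varepsilon_k\to0$ and uniformly bounded prices. The price converges in distribution to the competitive price. The bidders' total expected profit from the auction converges to its competitive level.*

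The gains from collusion therefore vanish with the bid increment, uniformly over protocols.

### 5.2. Learning to bid

Suppose that bidders play many sealed-bid auctions with fresh independent values, revising their bidding rules between rounds. A bidder's *untruthful swap regret* is the average gain he would have obtained by applying a fixed transformation to the value he feeds into his rule, and a fixed value-dependent transformation to the resulting bid. With finitely many values and bids, Fujii (2023) gives an efficient algorithm that drives this regret to zero.

Let a mediator draw one round uniformly and recommend bids by applying that round's rules to the reported values. If all regrets are at most $\varepsilon$, truthful and obedient play is an $\varepsilon$-equilibrium of this protocol. By Proposition 1, average expected revenue approaches the competitive level as regrets and the bid increment vanish. In particular, symmetric bidders with finitely many values who use such an algorithm do not learn to collude, whatever the prior.

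## 6. Conclusion

In the environments studied here, a ring can profit at a first-price or Dutch auction only if it has something beyond talk and advance payments. It might observe its members' values, control their bids, or condition rewards and punishments on what happens at the auction.

Our results do not cover correlated values, since Lemma 1 uses independence. Nor do they cover asymmetric bidders some of whom always value the object above the reserve price. The example in Section 4.3 shows that a result for that case would require further restrictions.

## Appendices

### A. Proof of Theorem 1

The function $\beta$ is nondecreasing, continuous on $[0,1]$ and locally Lipschitz on $(0,1]$. It satisfies
$$s\beta'(s)=(n-1)(v(s)-\beta(s))\ \text{ a.e.},\qquad v(s)-\beta(s)=s^{1-n}\int_{(0,s]}q^{n-1}\,dv(q).\tag{4}$$

Let $z=\Pr(W=0)$, and set $q_W=0$ when there is no sale. Define
$$P(x)=\Pr(p<x),\qquad Y(x)=\mathbb E(x-p)^+=\int_0^xP,\qquad Q_i(q)=\Pr(W=i\mid q_i=q).$$
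Let $R_i(q)=\mathbb E[p\mathbf 1\{W=i\}\mid q_i=q]+\pi_i(q)$, so that $U_i=vQ_i-R_i$. By (O1), $R_i$ is bounded. Finally, put
$$N(s)=\Pr(q_W\le s)=z+\sum_i\int_0^sQ_i,\qquad M(s)=\sum_i\int_0^sR_i .$$

**Step 1: adding the constraints.** Define
$$g(s,x)=(n-1)(v(s)-x)P(x)-Y(x),\qquad X(s,x)=\sum_i\mathbb E[(v(q_i)-v(s))^+\mathbf 1_{L_i(x)}].$$
We have
$$\sum_i\mathbf 1_{L_i(x)}\ge(n-1)\mathbf 1\{p<x\}+\mathbf 1\{W=0\},\qquad \sum_i\mathbb E[(x-p)^+\mathbf 1\{W=i\}]=Y(x)-zx.$$
Adding (2) and (3) over bidders therefore gives, for almost every $s$ and all $x\in[0,v(s)]$,
$$g(s,x)+X(s,x)\le D(s):=\sum_i\Delta_i(s)-zv(s).\tag{5}$$
Substituting $U_i=vQ_i-R_i$ and using (4), we obtain almost everywhere
$$D(s)=s^2\Big[v(s)\Big(\frac{N(s)}s\Big)'-\Big(\frac{M(s)}s\Big)'\Big],\qquad g(s,\beta(s))=s^2\Big(\frac{Y(\beta(s))}s\Big)'.\tag{6}$$

**Step 2: low prices.** We claim that
$$p\ge v(0)\ \text{ a.s.},\qquad\liminf_{s\downarrow0}\frac{Y(\beta(s))}{s}=0.\tag{7}$$

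Apply (1) with $x=0$ to type $q$ imitating type $s$. For almost all $q<s$, it gives $U_i(s)-U_i(q)\le v(s)-v(q)$. With $m(s)=s^{-1}\int_0^sv$, it follows that
$$\Delta_i(s)=\int_0^s\big[U_i(s)-U_i(q)-(v(s)-v(q))Q_i(q)\big]dq\le s(v(s)-m(s)).$$
By (5), for almost every $s$ and almost every $x\in[0,v(s)]$,
$$\frac{d}{dx}\big[(v(s)-x)Y(x)\big]\le g(s,x)\le ns(v(s)-m(s)).\tag{8}$$
Integrate (8) from $0$ to $x<v(0)$ and let $s\downarrow0$. This gives $Y(x)=0$, which proves the first claim.

Next integrate (8) from $v(0)$ to $\beta(s)$. Using (4) and $v-m=sm'$, we get
$$\beta'(s)\frac{Y(\beta(s))}s\le n(n-1)\,m'(s)\,(\beta(s)-v(0)).$$
If $\beta(S)>v(0)$, integration over $(0,S)$ and division by $\beta(S)-v(0)$ yield
$$\inf_{0<s\le S}\frac{Y(\beta(s))}s\le n(n-1)(m(S)-v(0)).$$
The same bound holds if $\beta(S)=v(0)$, because then $Y(\beta(S))=0$. Letting $S\downarrow0$ proves the second claim.

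**Step 3: integration.** Let $\delta(s)=D(s)-g(s,\beta(s))$, which is nonnegative by (5). By (6) and integration by parts,
$$\int_\eta^1\frac{\delta(s)}{s^2}ds=\Big[\frac{v(s)N(s)-M(s)-Y(\beta(s))}{s}\Big]_\eta^1-\int_{(\eta,1]}\frac{N(s)}s\,dv(s).$$
At the lower end, $v(\eta)N(\eta)-M(\eta)\ge\sum_i\int_0^\eta U_i\ge0$. At the upper end, $N(1)=1$ and
$$M(1)=\mathbb Ep+\sum_i\int_0^1\pi_i,\qquad Y(\beta(1))=\beta(1)-\mathbb Ep+\mathbb E(p-\beta(1))^+.$$
Let $\eta\downarrow0$ along a sequence given by (7), and use (4) to rewrite $v(1)-\beta(1)$. We obtain
$$\int_0^1\frac{\delta(s)}{s^2}ds+\int_{(0,1]}\frac{N(s)-s^n}{s}\,dv(s)+\sum_i\int_0^1\pi_i+\mathbb E(p-\beta(1))^+\le0.\tag{9}$$
Since $N(s)-s^n=\Pr(q_W\le s<\bar q)$, all four terms are nonnegative. Hence all four vanish. This proves part 3.

It also gives $\mathbb E[v(\bar q)-v(q_W)]=\int_{(0,1]}(N(s)-s^n)\,dv(s)=0$. If $z>0$, then $v(0)=0$ by (7), so $v(\bar q)=0$ almost surely when there is no sale. Together with (O1), this proves part 1.

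**Step 4: the price distribution.** We now know that $v(0)\le p\le\beta(1)$ almost surely. Let $s_0=\sup\{s:\beta(s)=v(0)\}$. If $s_0=1$, part 2 follows. Otherwise fix $a\in(s_0,1)$. By (4), there is $c>0$ with $v-\beta\ge c$ on $[a,1]$, and $\beta$ is bi-Lipschitz there.

Call $s$ *regular* if (2) and (3) hold at $s$ for all $i$ and $\delta(s)=0$. Almost every $s$ is regular. At a regular $s$, inequality (5) shows that $\beta(s)$ maximizes $g(s,\cdot)$ on $[0,v(s)]$. For regular $s\ge a$ and $0\le x-\beta(s)\le c/2$, this implies
$$(n-1)\frac c2\big(P(x)-P(\beta(s))\big)\le n(x-\beta(s)).$$
The points $\beta(s)$ with $s$ regular are dense in $[\beta(a),\beta(1)]$, and $P$ is monotone. So $P$ is Lipschitz on $(\beta(a),\beta(1)]$ and continuous at $\beta(1)$. In particular, $P(\beta(1))=1$.

For almost every $s\in(a,1)$, the first-order condition at the interior maximizer $\beta(s)$ reads
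$$(n-1)(v(s)-\beta(s))P'(\beta(s))=nP(\beta(s)).$$
By (4), this is $s(P\circ\beta)'=nP\circ\beta$. Hence $P(\beta(s))=s^n$ on $(a,1]$, and thus on $(s_0,1]$. Since $p\ge v(0)=\beta(s_0)$, part 2 follows.

**Step 5: the price itself.** Suppose that there is no atom above $r$, so that $v$ is strictly increasing where it is positive. Take a regular $s$ with $v(s)>0$. Since $\delta(s)=0$, we have $X(s,\beta(s))=0$, and (3) holds with equality at $x=\beta(s)$.

The first fact gives $\Pr(\{q_i>s\}\cap L_i(\beta(s)))=0$. The second then gives $p\ge\beta(s)$ almost surely on $\{W=i,\ q_i>s\}$. Using a countable dense set of such $s$ and part 1, we find that $p\ge\beta(\bar q)$ almost surely when $v(\bar q)>0$. The inequality is trivial when $v(\bar q)=0$. The two variables have the same distribution, so they are almost surely equal. ∎

### B. Proof of Theorem 2

Let $\rho=\prod_i\rho_i>0$.

**Step 1: the competitive equilibrium.** Almost every type $q_i<\rho_i$ abstains. Otherwise, with positive probability all values are below $r$ and someone buys at a loss.

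Let $G_i(x)$ be the probability that $i$ abstains or bids at most $x$. Thus $G_i(x)=\rho_i$ for $x<0$. Put $H=\prod_jG_j$ and $H_{-i}=\prod_{j\ne i}G_j\ge\rho$.

A bid $x\ge0$ wins with probability at most $H_{-i}(x)$, and any higher bid wins with probability at least $H_{-i}(x)$. So the payoff of a type $s>\rho_i$ is
$$u_i(s)=\max_{x\ge0}\,(v_i(s)-x)H_{-i}(x)\ \ge\ \rho\,v_i(s)>0.\tag{10}$$
His equilibrium bid attains this maximum. It cannot be an atom of a rival's bid distribution, since it would then win with probability strictly below $H_{-i}(x)$. Hence no two functions $G_i$ have a common jump, and ties have probability zero.

The maximum in (10) is convex in the value, and $H_{-i}(x)$ is a subgradient for every maximizer $x$. At a point of differentiability, this determines $H_{-i}(x)$ and hence $x$. The maximizer is therefore unique for all but countably many types.

Choose a maximizer $x_i(s)$ for each $s>\rho_i$, and put $h_i(s)=H_{-i}(x_i(s))$. Subgradients are monotone, so $h_i$ is nondecreasing. So is $x_i$, because no type chooses the higher of two bids with the same value of $H_{-i}$. It follows that $x_i(s)\le x$ for $\rho_i<s<G_i(x)$, and $x_i(s)>x$ for $s>G_i(x)$.

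Consequently, $x_i$ carries the measure $ds/s^2$ on $(\rho_i,1]$ to the Stieltjes measure $d(-1/G_i)$. Since there are no common jumps, the product rule gives $d(-1/H)=\sum_iH_{-i}^{-1}\,d(-1/G_i)$. Integrating over $(x,\infty)$, we get for every real $x$
$$\sum_i\Psi_i(x)=\frac1{H(x)}-1,\qquad\text{where }\ \Psi_i(x)=\int_{G_i(x)}^1\frac{ds}{s^2h_i(s)}.\tag{11}$$

**Step 2: adding the constraints.** Fix an obedient outcome. By (O1), $0\le\pi_i\le v_i$ almost everywhere, and $q_i>\rho_i$ almost surely on $\{W=i\}$.

Add (2) and (3) at $x=x_i(s)$, divide by $s^2u_i(s)$, integrate over $(\rho_i,1)$, and sum over $i$. By (10), every integrand is bounded except the nonnegative one in $Z$ below, so we may interchange integrals.

The terms involving $\pi_i$, moved to the left side, equal
$$\int_{\rho_i}^1\pi_i(q)\Big[\frac1{q\,u_i(q)}-\int_q^1\frac{ds}{s^2u_i(s)}\Big]dq\ \ge\ \int_{\rho_i}^1\frac{\pi_i(q)}{u_i(q)}\,dq,$$
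because $u_i$ is nondecreasing. We therefore obtain
$$\mathbb E[T]+\mathbb E[Z]+\sum_i\int_{\rho_i}^1\frac{\pi_i(q)}{u_i(q)}\,dq\le0,\tag{12}$$
where
$$Z=\sum_j\int_{\rho_j}^1\mathbf 1_{L_j(x_j(s))}\frac{(v_j(q_j)-v_j(s))^+}{s^2u_j(s)}\,ds\ge0$$
and $T$ is as follows.

If there is no sale, then $T=\sum_j\Psi_j(-1)=1/\rho-1$, by (11). If bidder $i$, of type $q$, buys at $p$, put $f(s)=(v_i(s)-p)/u_i(s)$. Then
$$T=\sum_{j\ne i}\Psi_j(p)+\int_q^1\frac{f(s)}{s^2}ds-\frac{f(q)}q-\int_{\rho_i}^1\frac{(x_i(s)-p)^+}{s^2u_i(s)}ds.$$

**Step 3: a pointwise bound.** Consider such a sale. Let $\gamma=G_i(p)$ and $\bar f=1/H_{-i}(p)$. By (10), $f(s)\le\bar f$ for all $s>\rho_i$.

We have $(x_i(s)-p)/u_i(s)=f(s)-1/h_i(s)$, so the last integral in $T$ equals $\int_\gamma^1f(s)\,ds/s^2-\Psi_i(p)$. Using (11) and $1/H(p)=\bar f/\gamma$, we find
$$T+1=\frac{\bar f-f(q)}{\gamma}+\int_q^\gamma\frac{f(s)-f(q)}{s^2}\,ds,\tag{13}$$
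where the integral is signed. We claim that
$$T+1\ge\bar f-f(q)\ge0.\tag{14}$$

If $q\ge\gamma$, use $f(s)\le\bar f$ in (13). This gives $T+1\ge(\bar f-f(q))/q$, and (14) follows.

If $q<\gamma$, it suffices to show that $f(s)\ge f(q)$ for $s\in(q,\gamma)$. For such $s$ we have $x_i(s)\le p\le v_i(q)<v_i(s)$. The inequality is clear if $p=v_i(q)$. Otherwise, since type $q$ could bid $x_i(s)$ in (10),
$$f(q)\le\frac{v_i(q)-p}{h_i(s)(v_i(q)-x_i(s))}\le\frac{v_i(s)-p}{h_i(s)(v_i(s)-x_i(s))}=f(s).$$
This proves (14).

**Step 4: equality.** Substituting into (12) gives
$$\frac{\Pr(W=0)}{\rho}+\mathbb E\big[(\bar f-f(q_W))\mathbf 1\{W\ne0\}\big]+\mathbb E[Z]+\sum_i\int_{\rho_i}^1\frac{\pi_i}{u_i}\le1.$$
By (O1), there is no sale when all values are below $r$, so the first term is at least one. It therefore equals one, and the other terms vanish.

Thus every $\pi_i$ is zero almost everywhere, and the object is sold exactly when some value exceeds $r$, almost surely. On a sale, $f(q_W)=\bar f$ says that $p$ is a maximizer in (10) for the winner's type. By uniqueness, $p=x_W(q_W)$ almost surely.

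Finally, $Z=0$ implies $q_j\le G_j(p)$ for every loser $j$. Equality has probability zero, because $p=x_W(q_W)$ and types are independent. So in the competitive equilibrium every such $j$ abstains or bids at most $x_W(q_W)$. Ties have probability zero, and hence $W$ is almost surely the competitive winner. ∎

### C. Proof of Proposition 1

Repeat the proof of Lemma 1 in the $k$th protocol, rounding floors up to an available level. Rounding costs at most $\varepsilon_k$. So (1) holds after adding $e_i^k(s)+\varepsilon_k$ to its left side. Caps give
$$U_i^k\ge-e_i^k,\qquad \mathbb E\big[(p-V_i(q_i)+r)^+\mathbf 1\{W=i\}\big]\le\varepsilon_k.$$
In particular, $0\le\pi_i^k\le v_i(1)+e_i^k$, so the functions $\pi_i^k$ are uniformly integrable.

Every subsequence thus has a further subsequence along which the laws of $(q_1,\dots,q_n,W,p)$ converge weakly and each $\pi_i^k$ converges weakly in $L^1$. The marginal law of the types is fixed. By Lusin's theorem, expectations therefore converge for bounded functions that are measurable in the types and continuous in $(W,p)$. Hence (O1) holds in the limit.

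Fix a rational $x\ge0$. Integrate the approximate version of (1) against $\phi(s)\psi(q)$, or against $\phi(s)$ on the diagonal, where $\phi$ and $\psi$ are bounded and nonnegative and $\phi$ vanishes when $v_i(s)<x$. The only term that is discontinuous in $(W,p)$ is the indicator of the open set $L_i(x)$. It appears on the right side with a nonnegative coefficient, so the inequality survives the limit. Thus (1) holds almost everywhere for all rational $x\in[0,v_i(s)]$. Its right side is left-continuous in $x$, so it holds for all $x$ in that interval.

The limit outcome is obedient. By Theorem 1 or Theorem 2, its price distribution and total expected profit are competitive. Since this is true along every subsequence, the proposition follows. ∎
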